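# Murphy's law for tilting characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the tilting characters of a fixed group $SL_d$, in arbitrarily large characteristic $p$, depend on the solutions of arbitrary polynomial equations modulo $p$. Every affine hypersurface over $\mathbb Q$ occurs, for some $d$, as the locus where a tilting multiplicity drops. For every $\varepsilon>0$ there is a $d$ such that, for all large $p$, modular and quantum tilting characters of $SL_d$ already differ at weights of size $p^{1+\varepsilon}$. Andersen's conjecture predicts $p^2$. There are corresponding statements for torsion in affine Schubert varieties, for symmetric groups, and for the generalized blob algebras of Martin and Woodcock. The proof realizes the permanent as a local intersection form.

## 1. Introduction

Martin and Woodcock [MW] introduced the generalized blob algebras and proposed that their decomposition numbers are computed by alcove geometry, through affine Kazhdan–Lusztig polynomials. They hoped that this would give access to open problems in modular Lie theory. In characteristic zero their proposal is a theorem of Bowman [B]. In characteristic $p$ one must use $p$-Kazhdan–Lusztig polynomials [LP, BCH], which also give the tilting characters of $SL_d$ [RW]. This leaves a basic question: *when the rank is fixed and $p$ is large, how far does alcove geometry determine these numbers?*

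Let $T(\nu)$ be the indecomposable tilting module of highest weight $\nu$ for $SL_d$ in characteristic $p>d$. Let $T_q(\nu)$ be its analogue for the quantum group at a complex primitive $p$-th root of unity. Put $|\nu|=\langle\nu+\rho,\theta^\vee\rangle$, where $\theta$ is the highest root, and
$$a_d(p)=\min\{|\nu| : \operatorname{ch}T(\nu)\neq\operatorname{ch}T_q(\nu)\}.$$
Andersen's conjecture [A] says that $a_d(p)\ge p^2$. Its counterparts are James's conjecture for symmetric groups [J] and a conjecture of Bowman and Cox that covers blob algebras [BC, §10.2]. For large $p$ it is the first step in the "generational philosophy" of Lusztig and Williamson, who record it as open [LW, Remark 2.2].

### Previous results

* For $SL_2$ and for the blob algebra of level two [CGM], the answer is governed by reflection hyperplanes. The torsion primes grow linearly with the length.
* Williamson [W] showed that torsion primes grow exponentially with the *rank*, disproving James's conjecture and the expected bounds in Lusztig's conjecture. For each fixed $d$, his examples involve only finitely many primes.
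* Speyer [Sp] found a small explicit counterexample to James's conjecture, with $p=7$.
* Speyer and Williamson have announced explicit counterexamples to Andersen's conjecture. We know this work only through [MR, §6], where the examples are described as having "no arithmetic component".

We therefore do not claim the bare failure of Andersen's conjecture as new. The new results are the arithmetic universality of Theorem A and the power savings of Theorem B. We know of no earlier superlinear lower bound for torsion primes in a fixed affine Weyl group.

### Results

For a sequence $J$ of simple reflections, let $\Theta_J$ be the corresponding composite of wall-crossing functors. Square brackets denote multiplicity as a direct summand.

**Theorem A.** *Let $f\ne0$ be a polynomial in $s$ variables with nonnegative integer coefficients. There exist an integer $d$, weights $\mu_0,\mu_1,\lambda_0,\lambda_1,\varpi_1,\dots,\varpi_s$ of $SL_d$, and a sequence $J$, all depending only on $f$, with the following property. For every prime $p>d$ and all integers $n_1,\dots,n_s\ge2$ prime to $p$, the weights*
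$$\mu=\mu_0+p\Big(\mu_1+\sum n_i\varpi_i\Big),\qquad \lambda=\lambda_0+p\Big(\lambda_1+\sum n_i\varpi_i\Big)$$
*are dominant, and*
$$[\Theta_JT(\mu):T(\lambda)]=\begin{cases}0&\text{if } f(1+\tfrac1{n_1},\dots,1+\tfrac1{n_s})=0\text{ in }\mathbb F_p,\\ 1&\text{otherwise.}\end{cases}$$
*The corresponding quantum multiplicity is always $1$.*

Positivity is no restriction: every hypersurface in $\mathbb A^s_{\mathbb Q}$ has such an equation after an affine change of coordinates (§5.4). For instance, the tilting characters of one fixed group detect the $\mathbb F_p$-points of a given elliptic curve.

**Theorem B.** *Fix $d$ and let $p\to\infty$.*

1. *If $d\ge10$, then $a_d(p)\le p^{7/4+o(1)}$.*
2. *If $m\ge3$ is odd and $d\ge56m+70$, then $a_d(p)=O(p^{1+1/m})$.*

So Andersen's conjecture cannot be repaired by replacing $p^2$ with $c(d)\,p^{1+\varepsilon}$, for any fixed $\varepsilon>0$. Arbitrary arithmetic already appears at this scale.

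**Corollary C.** *Let $0\ne g\in\mathbb Z[X_1,\dots,X_s]$ and $\varepsilon>0$. There is a family as in Theorem A such that the following holds for all large $p$. If $g$ has no zero in $\mathbb F_p^s$, the multiplicity is $1$ throughout the family. If $g$ has a zero, the multiplicity is $0$ for some member with $|\mu|\le p^{1+\varepsilon}$.*

With $g=X^3-2$, this behaviour is not determined by any congruence condition on $p$.

**Corollary D.** *Fix an odd $m\ge3$ and $d\ge56m+70$. The following hold for all large primes $p$.*

1. *Some Schubert variety of dimension $O(p^{1/m})$ in the affine flag variety of $SL_d$ has $p$-torsion in a stalk or costalk of its integral intersection cohomology complex.*
2. *For some $N=O(p^{1+1/m})$, the decomposition matrices of $\mathbb F_pS_N$ and of its complex Hecke algebra at a primitive $p$-th root of unity differ in an entry indexed by partitions with at most $d$ rows.*
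3. *Fix a quantum characteristic and an adjacency-free multicharge of level $d$, as in [LP]. In characteristic $p$, Kazhdan–Lusztig polynomials fail to give the decomposition numbers of some generalized blob algebra on $O(p^{1/m})$ strands.*

Everything follows from one computation in the Hecke category of the affine symmetric group. The notation is explained in §2.

**Theorem P.** *Let $\Gamma$ be a bipartite graph with $r$ vertices on each side, edge set $E$ of size $k$, and no isolated vertex. Assume that $\Gamma$ is simple or consists of one double edge. Let $d\ge4k+2r$. There is a word $J$, and for all integers $n_e\ge2$ $(e\in E)$ there are explicit dominant elements $w,x$, with the following property. Over any field $\Bbbk$ in which all $n_e$ are nonzero, $[B_wB_J:B_x]$ is $1$ if*
$$P_\Gamma=\sum_{M\text{ a perfect matching}}\ \prod_{e\in M}\Big(1+\frac1{n_e}\Big)$$
*is nonzero in $\Bbbk$, and is $0$ otherwise.*

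The word $J$ is modelled on the Kashiwara–Saito singularity [KS], whose torsion prime $2$ can be read as the number of perfect matchings of a double edge. The use of the nil Hecke ring follows [HW, W]. The main new ingredient is a three-strand configuration in which one strand winds about $n$ times relative to the other two. It gives an edge the weight $1+1/n$ at no further cost in rank.

## 2. Tools

### 2.1. Windows

Let $\widehat W$ be the group of bijections $y:\mathbb Z\to\mathbb Z$ with $y(i+d)=y(i)+d$. Then $\widehat W=W\rtimes\langle\pi\rangle$, where $W=\langle s_0,\dots,s_{d-1}\rangle$ is the affine symmetric group and $\pi(i)=i+1$. Put $W_f=\langle s_1,\dots,s_{d-1}\rangle$. Length and Bruhat order extend to $\widehat W$ as usual.

The *window* of $y$ is $(y(1),\dots,y(d))$. Write each entry as $P+dh_P$ with $1\le P\le d$. We call $P$ a *particle* and $h_P$ its *height*, and put $h(y)=(h_1,\dots,h_d)$. We use four standard facts.

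* Right multiplication by $s_i$, for $1\le i<d$, exchanges entries $i$ and $i+1$. It increases length exactly when the left entry is the smaller.
* Right multiplication by $\pi$ moves the first particle to the end and *raises* it, that is, adds $1$ to its height.
* The element $y$ is minimal in $W_fy$ exactly when $h_1\ge\dots\ge h_d$ and particles of equal height appear in increasing order. We call such a $y$ *dominant*.
* If $y'\le y$ and both height vectors are weakly decreasing, then $h(y')\le h(y)$ in the dominance order.

If $\sigma(i)$ is the particle in position $i$, the $p$-dilated dot action is $y\cdot0=p\,h(y)+\sigma\rho-\rho$.

### 2.2. The Hecke category

We use the diagrammatic Hecke category [EW] over a field $\Bbbk$. The realization has variables $z_1,\dots,z_d$ and roots $\alpha_i=z_i-z_{i+1}$, with indices modulo $d$. Let $B_y$ be the indecomposable objects and $B_{\underline v}$ the Bott–Samelson object of a word $\underline v$. We write $[B:B_y]$ for the total number of summands of $B$ that are shifts of $B_y$.

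Our words use the letters $s_1,\dots,s_{d-1}$ and $\pi$. This is only notation: move each $\pi$ to the right using $\pi s_i=s_{i+1}\pi$, and read $B_{y\pi^c}$ as $B_y$.

A *subexpression* assigns $1$ (used) or $0$ (omitted) to each letter $s_i$. The letters $\pi$ are always used. A letter is decorated U if it would increase the length of the running product, and D otherwise. The *defect* is $\#\mathrm{U0}-\#\mathrm{D0}$.

We quote four results.

**(H1)** [EW, JW]. The subexpressions of $\underline v$ with product $y$ index a basis of a vector space graded by defect. It carries a symmetric bilinear form of degree zero, the *intersection form*, whose rank is $[B_{\underline v}:B_y]$. In particular, if no defect is negative, only subexpressions of defect zero contribute.

**(H2)** [HW, Theorem 5.1]. Let $\epsilon,\epsilon'$ be subexpressions for $y$ without D1. Replace each letter $s$ by $\alpha_s$ if both are U0 there, by $1$ if exactly one is, and by the nil Hecke generator $\mathsf D_s$ otherwise. For the basis vectors chosen in [HW], $\langle\epsilon,\epsilon'\rangle$ is the coefficient of $\mathsf D_y$ in the resulting product.

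**(H3)** [RW, §4.2]. If $sy<y$, then every summand $B_z$ of $B_yB_{\underline v}$ satisfies $sz<z$.

**(H4)** [RW, So]. Let $\operatorname{char}\Bbbk=p>d$ and let $y,z$ be dominant. Then
$$[\Theta_JT(y\cdot0):T(z\cdot0)]=[B_yB_J:B_z].$$
The same holds for $T_q$ with $\Bbbk=\mathbb Q$. Here $\Theta_{s_i}$ crosses the wall between $y\cdot0$ and $ys_i\cdot0$.

We use (H2) for subexpressions of defect zero, where the coefficient is a scalar. Move all polynomials to the right using $f\mathsf D_s=\mathsf D_s\,s(f)+\partial_sf$. Only terms $\mathsf D_z$ with $z\le y$ occur, so left and right coefficients of $\mathsf D_y$ agree. This gives the following rule.

> **Evaluation rule.** We have $\langle\epsilon,\epsilon'\rangle=\sum_\eta\operatorname{val}(\eta)$. The sum is over subexpressions $\eta$ for $y$, without D1, that are $0$ wherever $\epsilon$ or $\epsilon'$ is U0.
>
> To compute $\operatorname{val}(\eta)$, start with the polynomial $1$ and read $\eta$ from left to right. At each $0$, let $P,Q$ be the left and right particles at that letter.
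>
> * If both $\epsilon,\epsilon'$ are U0 there, multiply by $z_P-z_Q$.
> * If exactly one is, do nothing.
> * If neither is, apply $\partial_{PQ}f=(f-f|_{z_P\leftrightarrow z_Q})/(z_P-z_Q)$.

## 3. The word for $w$

### 3.1. Definition

Divide the window into the following *blocks*:

* a block $A_i$ of size $2$ for each left vertex $i$;
* a block $G_e$ of size $3$ for each edge $e=ij$;
* a block $F_j$ of size $\deg j$ for each right vertex $j$;
* $d-4k-2r$ spare blocks of size $1$.

Their *home order* is
$$A_1,\ (G_{1j})_j,\ A_2,\ (G_{2j})_j,\ \dots,\ A_r,\ (G_{rj})_j,\ F_1,\dots,F_r,\ \text{spare blocks},$$
with $j$ decreasing inside each bracket. For the double edge the order is $A,G_e,G_{e'},F$, followed by the spare blocks.

Fill the positions with $d,d-1,\dots,1$ from left to right, and then exchange the last two particles of each $G_e$. This is the *home arrangement*. In it $G_e$ reads
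$$(L,K,S)=(c_e+1,\ c_e-1,\ c_e)$$
for some integer $c_e$. Distinct $c_e$ differ by at least $3$.

Suppose the window is cut into consecutive intervals $(X,Y,Z)$. A *turn* is a reduced word of $|X||Y|$ letters moving $X$ past $Y$, followed by $\pi^{|Y|}$. It produces $(X,Z,Y)$ and raises the particles of $Y$. The word $\underline w$ has two parts.

**Initial turns.** Cut the home arrangement into pieces $Z_1,\dots,Z_{d-k}$, where each pair $(K,S)$ is a piece and all other pieces are singletons. The identity window is $(Z_{d-k},\dots,Z_1)$. For $t=1,\dots,d-k-1$, make the turn with
$$X=(Z_1,\dots,Z_{t-1}),\qquad Y=(Z_{d-k},\dots,Z_{t+1}),\qquad Z=Z_t.$$
The result is the home arrangement, with $Z_t$ at height $t-1$.

**Edge turns.** For each edge $e$ in succession, make $n_e+1$ identical turns, numbered $0,\dots,n_e$. In these *$e$-turns*, $X$ ends with the first position of $G_e$, $Y$ is the rest of the window, and $Z$ is empty. Choose the reduced word to begin with the two letters that move the first position of $G_e$ past its other two. Call these two letters *special*.

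Let $w$ be the product of $\underline w$. Each turn raises exactly the particles $1,\dots,|Y|$, and $|Y|=c_e$ in an $e$-turn. Hence $w$ is dominant, its particles are in the home arrangement, and
$$h(w)=h^0+\sum_en_e\,\omega_{c_e},\qquad h_1(w)-h_d(w)=d-1+\sum_en_e.\tag{1}$$
Here $\omega_c=(1^c,0^{d-c})$, and $h^0$ does not depend on the $n_e$.

In any subexpression, a turn raises $|Y|$ distinct particles. It therefore raises at most $\min(b,|Y|)$ of the particles $1,\dots,b$. Thus
$$h(y)\le h(w)\quad\text{for the product $y$ of any subexpression of }\underline w.\tag{2}$$

### 3.2. Subexpressions near the top

Let $\beta_e$ be the simple root with entry $1$ in place $c_e$ and $-1$ in place $c_e+1$. For $I\subseteq E$ put $h^I=h(w)-\sum_{e\in I}\beta_e$.

**Lemma 1.** *The subexpressions of $\underline w$ with height vector $h^I$ are exactly the following. For each $e\in I$, with $n=n_e$, choose one of the patterns below for the special letters of the $e$-turns $\tau$ and $\tau+1$. All other letters are U1.*

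| pattern | turn $\tau$ | turn $\tau+1$ | final order of $G_e$ | defect |
|---|---|---|---|---|
| $\mathbf a_\tau$, $0\le\tau<n$ | U1 U0 | U1 D0† | $LKS$ | 0† |
| $\mathbf b_\tau$, $0\le\tau<n$ | U1 U0 | U0 D0 | $LSK$ | 1 |
| $\mathbf c_\tau$, $0\le\tau<n$ | U0 U0 | D0† U1 | $LSK$ | 1† |
| $\mathbf a_n$ ($\tau=n$) | U1 U0 | | $SKL$ | 1 |
| $\mathbf c_n$ ($\tau=n$) | U0 U0 | | $SLK$ | 2 |

*(† When $\tau=0$, the marked D0 is U0 and the defect is larger by $2$.)*

*At the end, each block holds its own particles in its home positions. Heights strictly increase from each block to the next, and from left to right inside each $A_i$ and $F_j$.*

*Proof.* Suppose $b$ is not one of the $c_e$. Then the first $b$ heights have the same sum as for $w$, so every turn raises exactly $\min(b,|Y|)$ of the particles $1,\dots,b$. Hence a turn raises $\{1,\dots,|Y|\}$, unless $|Y|=c_e$ for some $e$. In that case it raises $1,\dots,c_e-1$ and exactly one of $S,L$.

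Consider the initial turns in order. The only one with $|Y|=c_e$ has $Z=(L)$ and cannot raise $L$. So each initial turn raises its interval $Y$, which requires all its letters to be used.

Next consider an $e$-turn, assuming inductively that every block is in its home positions. After the special letters the window is $(X',G_e,Y')$. The raised particles are those of $Y'$ and two particles of $G_e$. Every particle of $X'$ must cross every raised particle, and the unraised particle of $G_e$ must cross $Y'$. This needs $|X'||Y|+|Y'|$ crossings, which is the number of remaining letters. So all these letters are used, and the blocks return home.

An $e$-turn raises all blocks to the right of $G_e$ and none to its left. Heights therefore keep increasing from block to block. It follows that all non-special letters are U1. This is also clear for the initial turns.

It remains to examine the special letters. An $e$-turn changes the order $PQR$ of $G_e$ as follows:
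$$11:\ PQR,\qquad 10:\ RQP,\qquad 01:\ QPR,\qquad 00:\ RPQ.$$
The unraised particle is the first one in the new order. If $e\notin I$, it must be $L$ in every $e$-turn. If $e\in I$, it must be $S$ in one turn $\tau$ and $L$ in all the others. Starting from $LKS$, this gives exactly the listed bit patterns.

For the decorations, normalize the height of $L$ before turn $0$ to be $0$. Turns for other edges shift the three heights equally. The heights of $(L,S,K)$ are $(0,\tau+1,\tau+1)$ before turn $\tau$ and $(1,\tau+1,\tau+2)$ after it. At equal heights the window entries satisfy $K<S<L$. This gives the decorations in the table and shows that all other special letters are U1. ∎

### 3.3. Values of the patterns

For $I\subseteq E$, obtain $\underline w_I$ from $\underline w$ by deleting the second special letter of the $e$-turns $n_e-1$ and $n_e$, for each $e\in I$. Its product $w_I$ has the home arrangement and height vector $h^I$.

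Subexpressions of $\underline w_I$ are subexpressions of $\underline w$ that vanish at the deleted letters. For $e\in I$, this leaves only the patterns $\mathbf a_{n_e-1}$ and $\mathbf b_{n_e-1}$ in Lemma 1. Their defects are still $0$ and $1$, because the deleted letters are one U0 and one D0. This uses $n_e\ge2$.

**Lemma 2.** *Let $e\notin I$ and $n=n_e$. Suppose $\epsilon,\epsilon'$ have patterns $\mathbf a_\tau,\mathbf a_{\tau'}$ at $e$, with $1\le\tau,\tau'\le n$. In the evaluation rule, at most one pattern of $\eta$ at $e$ survives the $e$-turns. Its contribution is as follows.*

| case | factor | final order |
|---|---|---|
| $\tau=\tau'<n$ | $-2$ | $LKS$ |
| $\tau'=\tau\pm1$ | $1$ | $LKS$ |
| $\tau=\tau'=n$ | $z_L-z_S$ | $SKL$ |
| otherwise | $0$ | |

*If $e\in I$ and $\epsilon,\epsilon'$ have pattern $\mathbf a_{n-1}$, the factor is $1$ and the order is $LKS$.*

*Proof.* The only U0 of $\mathbf a_\tau$ is the second special letter of turn $\tau$. A divided difference in the variables of $G_e$ gives zero if it is applied before any of these variables has appeared.

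If $\tau=\tau'<n$, this leaves $\mathbf a_\tau$ and $\mathbf b_\tau$. The first gives $\partial_{SL}(z_L-z_S)=-2$. The second applies two divided differences to a linear form and gives $0$. If $\tau=\tau'=n$, only $\mathbf a_n$ remains.

If $\tau<\tau'$, the second special letter must be omitted in both turns. This forces $\tau'=\tau+1$ and pattern $\mathbf a_\tau$ or $\mathbf b_\tau$. They give $1$ and $\partial_{SK}1=0$ respectively. The case $e\in I$ is the same. ∎

Let $C_n$ be the Cartan matrix of type $A_n$, so that $\det C_n=n+1$. For the rest of the proof of Theorem P, all $n_e$ are nonzero in $\Bbbk$.

**Lemma 3.** *Suppose $h(y)=h^{I'}$. If $I'\supseteq I$ and $y=w_{I'}$, then*
$$[B_{\underline w_I}:B_y]=\prod_{e\in I'\setminus I}(n_e-1).$$
*Otherwise this multiplicity is $0$.*

*Proof.* By Lemma 1 no defect is negative. Defect zero requires $I'\supseteq I$ and, at each $e\in I'$, a pattern $\mathbf a_\tau$ with $1\le\tau<n_e$. This forces $y=w_{I'}$. By Lemma 2 the form is then $\bigotimes_{e\in I'\setminus I}(-C_{n_e-1})$, which is nondegenerate. Apply (H1). ∎

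## 4. The word $J$ and the permanent

### 4.1. Definition

The word $J$ uses only $s_1,\dots,s_{d-1}$ and does not depend on the $n_e$. It has three parts.

**Opening.** On each $A_i$ and each $F_j$, write a reduced word for the longest permutation.

**Transport.** For $i=r,r-1,\dots,1$, treat the edges $e=ij$ in order of decreasing $j$. When $e$ is treated, $G_e$ is immediately to the right of $A_i$. Write, in this order:

1. the letter between $A_i$ and $G_e$, called a *contact*;
2. a reduced word moving the block $G_e$ to the right until it is immediately to the left of $F_j$;
3. the letter between $G_e$ and $F_j$, also called a contact.

The positions of the blocks are tracked as though the contacts were omitted. With this schedule, $G_e$ passes only blocks that follow it in the home order.

For the double edge, use instead the contacts $A|G_e$ and $G_{e'}|F$, then the nine letters moving $G_e$ past $G_{e'}$, then the contacts $A|G_{e'}$ and $G_e|F$.

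**Closing.** Let $\sigma_1,\sigma_2,\dots$ denote the simple reflections inside a block. Write $\sigma_1\sigma_2\sigma_1$ on each $G_e$. Write $\sigma_1\sigma_2\cdots\sigma_{b-1}$ on each $A_i$ and $F_j$, where $b$ is the size of the block.

Let $x$ be the element with height vector $h^E$ in which each block holds its own particles in its final positions, with decreasing window entries. Thus each $G_e$ reads $KSL$. The vector $h^E$ is strictly decreasing, so $x$ is dominant.

### 4.2. Subexpressions for $x$

Fix $I\subseteq E$ and consider subexpressions of $\underline w_IJ$ with product $x$. The word $J$ does not change heights, so Lemma 1 describes their first part, with a pattern at every edge.

**Lemma 4.** *Every contact is U0, and every other transport letter is U1.*

*Proof.* Suppose first that $\Gamma$ is simple. We use induction on $G_e$ in the home order.

Outside its own step, $G_e$ is involved in the transport only when an earlier block $G_{e'}$ passes it. By induction those letters are all used, so they preserve the contents of $G_e$. The opening and closing act inside blocks. Therefore $G_e$ holds its own particles both before and after its step.

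The second contact of this step is omitted, since otherwise it would bring a foreign particle into $G_e$. Suppose $G_e$ moves past $b$ positions. Its particles must advance by $3b$ in total. Each of the $3b$ moving letters contributes at most $1$, and the first contact would contribute $-1$ if used. So that contact is omitted and all moving letters are used.

For the double edge, the same argument for $G_e$ shows that its two contacts are omitted and the nine moving letters are used. The other two contacts are then the only letters that could change the contents of $A$ and of $F$, so they are omitted too.

Finally, at each of these letters the left particle comes from an earlier block in the home order than the right particle. By Lemma 1 it has smaller height, so the decoration is U. ∎

A subexpression for $x$ is thus given by independent choices inside the blocks.

**Lemma 5.** *No subexpression for $x$ has negative defect. Those of defect zero contain no D1 and are indexed by the choices of a pattern $\mathbf a_{\tau_e}$, $1\le\tau_e\le n_e$, for each $e\notin I$. Their only U0's in $J$ are the contacts.*

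*Proof.* The contacts contribute $2k$ to the defect.

A block $A_i$ or $F_j$ of size $b$ has $\binom b2+b-1$ letters and must be reversed. So it has at most $b-1$ zeros, and its defect is at least $1-b$. A first zero in the opening would be U0. Equality therefore holds exactly when the opening is all U1 and the closing is all D0. These minima add up to $-r-(k-r)=-k$.

For $G_e$, the window entries satisfy $L<S<K$. The subexpressions of $\sigma_1\sigma_2\sigma_1$ that end at $KSL$ are the following.

| starting order | closing | defect |
|---|---|---|
| $LKS$ | U1 U1 D0 | $-1$ |
| $LSK$ | U1 U1 U1 | $0$ |
| $SKL$ | U1 D0 D0 | $-2$ |
| $SKL$ | U0 D0 U1 | $0$ |
| $SLK$ | D0 U1 U1 | $-1$ |

Add these to the defects in Lemma 1. The total for $G_e$ is at least $-1$. Equality holds exactly once for each $\mathbf a_\tau$ with $1\le\tau\le n_e$. For $e\in I$, only $\tau=n_e-1$ is available. The least total defect is $2k-k-k=0$. ∎

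### 4.3. The intersection form

Let $R_n$ be the $n\times n$ matrix whose only nonzero entry is a $1$ in position $(n,n)$.

**Lemma 6.** *Up to an overall sign, the defect zero intersection form of $\underline w_IJ$ at $x$ is*
$$\sum_{M\supseteq I}\ \bigotimes_{e\notin I}\begin{cases}C_{n_e}&e\in M,\\ R_{n_e}&e\notin M,\end{cases}\tag{3}$$
*where $M$ runs over perfect matchings.*

*Proof.* We apply the evaluation rule. During the transport, let $\xi_i$ be the variable of the last particle of $A_i$, and $\zeta_j$ that of the first particle of $F_j$. Let $g_e,g'_e$ be the variables of the first and last particles of $G_e$. The contacts contribute
$$\prod_{e=ij}(\xi_i-g_e)(g'_e-\zeta_j).$$
Each divided difference involves the variables of one block, and the final answer is a scalar. So we may expand this product, evaluate each block separately, and keep constant terms.

*The blocks $A_i$ and $F_j$.* A zero in the opening gives value $0$, so the whole closing is omitted. On $A_i$, the closing sends $\xi_i$ to $-1$. On $F_j$, of size $b$, the successive divided differences send $\zeta_j^{\,b-1}$ through complete symmetric polynomials to $1$. By degree, all other powers of $\xi_i$ and $\zeta_j$ give constant term $0$.

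*The block $G_e$.* By degree, only the monomials $g_e$ and $g'_e$ contribute. Lemma 2 leaves two orders.

In the order $LKS$, the closing applies $\partial_{KS}$. It sends $g_e=z_L$ to $0$ and $g'_e=z_S$ to $-1$.

In the order $SKL$, there is a factor $z_L-z_S$, and $g_e=z_S$, $g'_e=z_L$. The two closings apply $\partial_{KS}\partial_{SL}$ and $\partial_{KL}\partial_{SK}$. We compute
$$\partial_{KS}\partial_{SL}\big((z_L-z_S)z_S\big)=1,\qquad \partial_{KL}\partial_{SK}\big((z_L-z_S)z_S\big)=-2,$$
$$\partial_{KS}\partial_{SL}\big((z_L-z_S)z_L\big)=1,\qquad \partial_{KL}\partial_{SK}\big((z_L-z_S)z_L\big)=1.$$
So in this case $g_e$ gives $-1$ and $g'_e$ gives $2$.

Combine this with the factors of Lemma 2. For $e\notin I$, as matrices in $(\tau,\tau')$, the monomial $g'_e$ gives $C_{n_e}$ and $g_e$ gives $-R_{n_e}$. The edge $e=ij$ therefore contributes
$$\xi_iC_{n_e}-\zeta_jR_{n_e}.$$
An edge $e=ij\in I$ contributes $-\xi_i$.

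We must now extract the coefficient of $\prod_i\xi_i\prod_j\zeta_j^{\deg j-1}$. The edges that supply a $\xi$ must meet every left vertex once and every right vertex once. So they form a perfect matching containing $I$. All terms have the same sign. ∎

### 4.4. Proof of Theorem P

The matrix $C_{n-1}$ is invertible when $n\ne0$ in $\Bbbk$. Replace the last basis vector of $\Bbbk^n$ by its component that is $C_n$-orthogonal to the others. Then
$$C_n\cong C_{n-1}\oplus\big(1+\tfrac1n\big),\qquad R_n\cong0\oplus(1)$$
simultaneously. Put
$$P_{I'}=\sum_{M\supseteq I'}\ \prod_{e\in M\setminus I'}\Big(1+\frac1{n_e}\Big).$$
The form (3) becomes the orthogonal sum, over $I'\supseteq I$, of the forms $P_{I'}\bigotimes_{e\in I'\setminus I}C_{n_e-1}$. Let $\chi_{I'}$ be $1$ if $P_{I'}\ne0$ in $\Bbbk$, and $0$ otherwise. By (H1),
$$[B_{\underline w_I}B_J:B_x]=\sum_{I'\supseteq I}\chi_{I'}\prod_{e\in I'\setminus I}(n_e-1).\tag{4}$$

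On the other hand, the left side equals $\sum_y[B_{\underline w_I}:B_y]\,[B_yB_J:B_x]$. Consider a nonzero term. By (H3), $y$ is dominant. Also $x\in y'W_f$ for some $y'\le y$, and $h(y')=h^E$. Together with (2), this gives
$$h^E\le h(y)\le h(w).$$
The difference $h(w)-h^E$ is a sum of distinct simple roots, so $h(y)=h^{I'}$ for some $I'$. Lemma 3 now gives
$$[B_{\underline w_I}B_J:B_x]=\sum_{I'\supseteq I}[B_{w_{I'}}B_J:B_x]\prod_{e\in I'\setminus I}(n_e-1).\tag{5}$$

Comparing (4) and (5) by descending induction on $I$, we get $[B_{w_I}B_J:B_x]=\chi_I$ for all $I$. The case $I=\varnothing$ is the theorem. ∎

## 5. Applications

### 5.1. Proof of Theorem A

We use the standard encoding of formulas by permanents [V]. Let $\Phi$ be a formula built from variables and the constant $1$ using $+$ and $\times$. Suppose it has $a$ leaves and $b$ multiplications.

Represent each leaf by a directed path of two arcs, labelled by the leaf and by $1$. Represent sums by parallel composition and products by series composition. This gives an acyclic network with $2a$ arcs and $a+b$ internal vertices. The sum over source-to-sink paths of the products of labels is $\Phi$.

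Define $\Gamma$ as follows. Take a left copy of every vertex except the sink, and a right copy of every vertex except the source. Each arc gives an edge. Also join the two copies of each internal vertex by an edge labelled $1$. This graph is simple, its perfect matchings correspond to the source-to-sink paths, and
$$4k+2r=14a+6b+2.\tag{6}$$

Put $u(n)=\frac23(1+\frac1n)$, so that $u(2)=1$. Take $n_e=n_i$ on edges labelled by the $i$-th variable, and $n_e=2$ on all other edges. Every perfect matching has $r$ edges, so
$$P_\Gamma=(3/2)^r\,\Phi\big(u(n_1),\dots,u(n_s)\big).\tag{7}$$

Given $f$, choose a formula for $\Phi(U)=2^{\deg f}f(3U/2)$, which has nonnegative integer coefficients. Up to powers of $2$ and $3$, $P_\Gamma$ then equals $f(1+1/n_1,\dots,1+1/n_s)$. It is positive as a rational number.

Put $\mu=w\cdot0$ and $\lambda=x\cdot0$. The orders of the particles in $w$ and $x$, and the difference $h(w)-h(x)$, do not depend on the $n_i$. By (1), $\mu$ and $\lambda$ have the stated form. Theorem P and (H4) finish the proof. ∎

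### 5.2. Two lemmas

**Lemma 7.** *In Theorem P, suppose that $\Gamma$ has a perfect matching, that $p>d$ divides no $n_e$, and that $P_\Gamma=0$ in $\mathbb F_p$. Then there is a dominant $z$ with $\operatorname{ch}T(z\cdot0)\ne\operatorname{ch}T_q(z\cdot0)$ and*
$$|z\cdot0|<p\Big(d+\sum n_e\Big),\qquad \ell(z)\le\binom d2\Big(d+\sum n_e\Big).$$

*Proof.* By (2), every summand $B_z$ of $B_wB_J$, in any characteristic, has $h(z)\le h(w)$. Suppose the two characters agreed for all dominant $z$ with $h(z)\le h(w)$. Then $\Theta_JT(w\cdot0)$ and $\Theta_JT_q(w\cdot0)$ would have the same character, and hence the same multiplicities. By Theorem P their multiplicities at $x\cdot0$ are $0$ and $1$, a contradiction.

The bounds follow from (1), since $h_1(z)-h_d(z)\le d-1+\sum n_e$. ∎

The next lemma adapts Glibichuk's argument [G] for the Erdős–Graham problem.

**Lemma 8.** *Let $m=2\kappa-1$ with $\kappa\ge2$. Let $\varphi=Y_1Y_2+Y_3Y_4$, where the $Y_i$ are sums of disjoint sets of $2\kappa$ variables. For large $p$, every element of $\mathbb F_p$ equals $\varphi(1+1/n_1,\dots,1+1/n_{8\kappa})$ for some integers $2\le n_i\le p^{1/m}$.*

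*Proof.* Put $N=(p/\kappa)^{1/m}$. Let $\mathcal A\subseteq\mathbb F_p$ consist of the sums $\sum(1+1/q_i)$ over sets of $\kappa$ distinct primes $q_i\le N$.

Different sets give different rational numbers. Multiplying their difference by all $2\kappa$ denominators gives a nonzero integer of absolute value less than $\kappa N^m=p$. So the sums are distinct modulo $p$. Hence $|\mathcal A|\gg(N/\log N)^\kappa$, and $|\mathcal A|^2/p\to\infty$.

Choose $\mathcal B\subseteq\mathcal A$ with $\mathcal B\cap(-\mathcal B)=\varnothing$ and $|\mathcal B|\ge(|\mathcal A|-1)/2$. For large $p$ we have $V:=|\mathcal A||\mathcal B|\ge2p$.

For $t\neq0$, let $Q(t)$ count the solutions of $a+tb=a'+tb'$ with $a,a'\in\mathcal A$ and $b,b'\in\mathcal B$. Then $Q(-t)=Q(t)$ and $\sum_{t\ne0}Q(t)\le(p-1)V+V^2$. So some $t$ satisfies
$$Q(t)\le V+\frac{V^2}{p-1}<\frac{2V^2}{p}.$$
By Cauchy–Schwarz, both $\mathcal A+t\mathcal B$ and $\mathcal A-t\mathcal B$ have more than $p/2$ elements.

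The first set therefore meets its negative, which gives $a_1+a_2=-t(b_1+b_2)$ with $b_1+b_2\ne0$. Consequently
$$(b_1+b_2)(\mathcal A-t\mathcal B)=(b_1+b_2)\mathcal A+(a_1+a_2)\mathcal B$$
has more than $p/2$ elements. Every residue is a sum of two of them, and so has the form $(b_1+b_2)(a+a')+(a_1+a_2)(b+b')$. ∎

### 5.3. Proof of Theorem B

(1) For the double edge, $4k+2r=10$ and $P_\Gamma=2+1/n+1/n'$. For $n,n'$ prime to $p$, this vanishes exactly when
$$(2n+1)(2n'+1)\equiv1\pmod p.$$
By the Weil bound for Kloosterman sums, the number of solutions with $2\le n,n'\le H<p$ is $H^2/p+O(p^{1/2+o(1)})$; see [Sh]. So there is a solution with $H=p^{3/4+o(1)}$. Apply Lemma 7.

(2) Apply §5.1 to the formula $\varphi$, which has $8\kappa$ leaves and two multiplications. By (6), it needs $d\ge112\kappa+14=56m+70$. Since $\varphi$ is homogeneous, (7) and Lemma 8 give integers $n_e\le p^{1/m}$ with $P_\Gamma=0$ in $\mathbb F_p$. Apply Lemma 7. ∎

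**Example.** Taking $(n,n')=(2,3)$ in (1) gives $P_\Gamma=17/6$. Hence $a_{10}(17)<15\cdot17$, and Andersen's conjecture fails for $SL_{10}$ in characteristic $17$.

### 5.4. Proof of Corollary C

We first make the coefficients of $g$ positive. Let $g_\delta$ be its top homogeneous part, of degree $\delta$. After changing sign if necessary, choose $v\in\mathbb Q^s$ with $g_\delta(v)>0$, and choose a rational basis $v_1,\dots,v_s$ close to $v$. Then $g_\delta(\sum X_iv_i)$ is close to $g_\delta(v)(\sum X_i)^\delta$, so every monomial of degree $\delta$ has a positive coefficient.

Substituting $X_i+c$ for each $X_i$, with $c$ large, makes the lower coefficients positive as well. Clearing denominators gives a polynomial $f$ with nonnegative integer coefficients. For large $p$, it has a zero modulo $p$ exactly when $g$ does.

Choose an odd $m\ge3$ with $1/m<\varepsilon$. Substitute a separate copy of $\varphi$ for each variable of $f$, and apply Theorem A. If $f$ has no zero, the multiplicity is always $1$. If it has one, Lemma 8 reaches it with all $n_i\le p^{1/m}$, and then $|\mu|=O(p^{1+1/m})$. ∎

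### 5.5. Proof of Corollary D

Take $z$ from the proof of Theorem B(2). It has length $O(p^{1/m})$. By the character formulas of [RW, So], its $p$-canonical basis element differs from its Kazhdan–Lusztig basis element.

(1) The $p$-canonical basis records the stalks of parity sheaves [RW, Part 3]. Suppose the stalks and costalks of the integral intersection cohomology complex of $z$ had no $p$-torsion. Its reduction modulo $p$ would then be the parity sheaf [JMW], and the two basis elements would agree.

(2) Regard $\nu=z\cdot0$ as a partition with $\nu_d=0$. It is $p$-regular and has size $O(p^{1+1/m})$. The Weyl multiplicities $(T(\nu):\Delta(\nu'))$ equal the decomposition numbers $[S^{\nu'}:D^\nu]$, and likewise in the quantum case [D, DPS].

(3) The $p$-canonical basis element is a nonnegative combination of Kazhdan–Lusztig basis elements [JW]. So ${}^ph_{y,z}(1)\ne h_{y,z}(1)$ for some $y\le z$. By [BCH, Corollary B], ${}^ph_{y,z}(1)$ is a decomposition number of any level $d$ blob algebra whose labels include the corresponding two weights. These weights have coordinates $O(\ell(z))$. Adding a common multiple of $(1,\dots,1)$ makes them labels for an algebra on $O(\ell(z))$ strands. ∎

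### 5.6. What remains open

We have not optimized the ranks, and we prove no upper bound on torsion. In particular, we do not know whether some single $d$ has torsion primes growing faster than every power of the length.
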